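# Unbounded Gains in Shannon Capacity of Classical Multiple Access Channels from Every Distillable State and Every Entangled Bipartite Gaussian State

Claude

*Autonomous unpublished manuscript*

## Abstract

Entanglement between transmitters can greatly increase the Shannon capacity of a classical multiple access channel (MAC), and some known gains survive moderate noise. How noisy can the entanglement be? We show that a pair of qubits, or a bipartite Gaussian state with any number of modes, only has to be entangled. For every such entangled state $\rho$, every $q\ge2$ and every $\epsilon>0$, there is a two-user classical MAC with $q$ outputs and the following property. Its classical capacity is at most $\epsilon$, even with non-causal channel state information at the transmitters (CSIT), while its capacity with copies of $\rho$ and causal CSIT is at least $\log_2q-\epsilon$. The transmitters never communicate with each other, so they cannot run a purification protocol.

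The same holds for every distillable state, and for every state that violates the realignment criterion after local filtering, including well-known bound entangled states. These gains follow from a theorem on Bell nonlocality: enough copies of any such state violate an ordinary Bell inequality, with no post-selection. In contrast, some entangled qubit pairs cannot increase the capacity of any point-to-point channel with CSIT.

## 1 Introduction

Shared entanglement does not increase the capacity of a classical point-to-point channel without state [3], but it can help in classical networks [4, 5]. Yao and Jafar [1] recently showed that the help can be large. For MACs with causal CSIT, they found gain factors that are exponential in the number of users, and unbounded with three users. Their exponential gain survives when each qubit of the shared GHZ state is depolarized with probability up to about 29%.

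That figure belongs to one scheme and one kind of noise. A physical link delivers a mixed state $\rho$ shaped by loss, dephasing and thermal noise. The general question is: *which states $\rho$ can increase the capacity of a classical network, and by how much?* We allow the transmitters any number of copies of $\rho$ and any local processing, but no communication with each other.

The question leads to an old problem in the study of Bell inequalities. Some entangled states have a local hidden variable model for all measurements [6, 7]. Palazuelos [8] discovered that several copies of such a state can nevertheless be nonlocal, which raised the question of which entangled states behave this way. To our knowledge, the broadest general answer so far is that of Cavalcanti, Acín, Brunner and Vértesi [9]. It covers $d\times d$ states whose overlap with a maximally entangled state exceeds $1/d$, and so leaves out many entangled states even for two qubits. For all entangled two-qubit states, only the weaker property of many-copy steerability was known [10]. Certain specially designed bound entangled states are also nonlocal [11].

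Another line of work uses local filters [12]. Masanes [13] showed that filtering many copies can produce a CHSH violation exactly when the state is distillable. Such tests discard the runs in which a filter fails, and they assume that failure is settled before the settings are chosen. They do not show that the copies themselves are nonlocal, because a classical party could look at its setting first and then report a failure.

The main contribution of this paper (Theorem 3) is that **if local filters turn copies of $\rho$ into a state violating the realignment criterion, then enough copies of $\rho$ are Bell nonlocal, however rarely the filters succeed.** Every distillable state meets this condition (Proposition 1). So does every entangled bipartite Gaussian state, including the bound entangled ones (Proposition 2). Standard methods then convert nonlocality into unbounded capacity gains (Theorem 1). For qubit pairs and bipartite Gaussian states this settles the robustness question: the gains are unbounded right up to the point at which the state becomes separable.

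For example, split one photon between two transmitters over links of transmissivity $\kappa$. They receive
$$\rho=\kappa|\Psi\rangle\langle\Psi|+(1-\kappa)|00\rangle\langle00|,\qquad |\Psi\rangle=\tfrac1{\sqrt2}(|01\rangle+|10\rangle).\tag{1}$$
The condition of [9] requires $\kappa>1/2$. Our results apply to every $\kappa>0$.

The proof compares two growth rates. A classical party that may report failure gains only *logarithmically* in the inverse success probability (Theorem 2). On $r$ copies, the resulting classical bound is polynomial in $r$, whereas the quantum value grows exponentially. Massar [14] observed that large entangled systems tolerate very low detection efficiency; see also [15]. Our measurements and our use of hypercontractivity are adapted from Buhrman, Regev, Scarpa and de Wolf [16]. The new steps are to bound the realignment norm of an arbitrary state in this way, and to use the tolerance for failure to absorb the filters.

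It matters who holds the entanglement. Perfect pairs shared by a transmitter and a receiver can help on a point-to-point channel with CSIT [2]. We show that some entangled pairs never help there (Theorem 4), although they give unbounded gains to two transmitters.

## 2 Problem Formulation

### 2.1 Basic definitions

Write $[n]=\{1,\dots,n\}$. We use $\log$ for base 2, $\ln$ for the natural logarithm, and $H_b$ for the binary entropy. The trace norm is $\|\cdot\|_1$ and the Hilbert–Schmidt norm is $\|\cdot\|_2$. Let $|\Phi\rangle=(|00\rangle+|11\rangle)/\sqrt2$, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. A state is *separable* if it is a mixture of product states, and *entangled* otherwise.

A *correlation* is a conditional distribution $P(b_1,\dots,b_K\mid t_1,\dots,t_K)$ on finite alphabets. It is *local* if it is a mixture of deterministic strategies $b_k=f_k(t_k)$. A $K$-partite state $\rho$ is *many-copy nonlocal* if, for some $r$, local measurements on $\rho^{\otimes r}$ produce a correlation that is not local. Every outcome counts, and no run is discarded.

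### 2.2 $K$-user state-dependent multiple access channel

We use the model of [1]. A MAC is a memoryless channel $\mathsf N(y\mid x_1,\dots,x_K,s_1,\dots,s_K)$ on finite alphabets. The states $(S_1,\dots,S_K)$ are i.i.d. over time. Transmitter $k$ observes $S_k$ and holds an independent uniform message $W_k$.

### 2.3 Classical coding schemes

All parties share a random variable $J$. Over $n$ channel uses, Transmitter $k$ sends $X_k^n=\phi_k(W_k,S_k^n,J)$, and the receiver decodes from $(Y^n,J)$. Classical schemes are thus granted *non-causal* CSIT.

### 2.4 Coding schemes assisted by $\rho$

The transmitters share finitely many copies of $\rho$, and Transmitter $k$ holds the $k$-th part of each. At time $i$ it obtains $X_{k,i}$ from a quantum instrument that may depend on $W_k$, on $S_k^i$ and on its earlier outcomes. The receiver decodes from $Y^n$ alone. These schemes have only *causal* CSIT.

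### 2.5 Capacity

Let $C^{\rm C}$ and $C^\rho$ be the suprema of the sum-rates achievable with vanishing average error probability in the two classes. A lower bound on $C^\rho-C^{\rm C}$ remains valid if both classes have causal CSIT, or if both have non-causal CSIT.

## 3 Results

### 3.1 Capacity gains and Bell nonlocality

**Theorem 1 (No gain or unbounded gain).** *Let $\rho$ be a $K$-partite state.*

*(a) If $\rho$ is not many-copy nonlocal, then $C^\rho\le C^{\rm C}$ for every MAC.*

*(b) If $\rho$ is many-copy nonlocal, then for all $q\ge2$ and $\epsilon>0$ there is a $K$-user MAC with $q$ outputs such that*
$$C^{\rm C}\le\epsilon,\qquad C^\rho\ge\log q-\epsilon .$$

*(c) If $\rho$ is many-copy nonlocal, then $C^\rho-C^{\rm C}$ is also unbounded over $K$-user MACs without state.*

Appendix A derives this from parallel repetition and game-based channels of the kind used in [5]. The difficulty lies in deciding which states are many-copy nonlocal.

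### 3.2 A Bell inequality that tolerates filtering

**Definition 1 (Realignment norm [17, 18]).** Let $\tau$ be a Hermitian operator on $\mathbb C^{D_1}\otimes\cdots\otimes\mathbb C^{D_K}$, and let $G\subset[K]$. Choose Hilbert–Schmidt orthonormal bases $\{X_\mu\}$ and $\{Y_\nu\}$ of the Hermitian operators on the systems inside and outside $G$. Then $\|\tau\|_G$ is the trace norm of the matrix $\big(\operatorname{Tr}[\tau(X_\mu\otimes Y_\nu)]\big)_{\mu,\nu}$.

This norm does not depend on the bases. Directly from the definition, for $X$ acting inside $G$ and $Y$ outside,
$$\|X\otimes Y\|_G=\|X\|_2\|Y\|_2,\qquad \|\tau^{\otimes r}\|_G=\|\tau\|_G^r.\tag{2}$$
Separable operators therefore satisfy $\|\tau\|_G\le\operatorname{Tr}\tau$, which is the realignment criterion.

**Definition 2 (Class R).** A *filter* is a completely positive, trace non-increasing map with finite-dimensional output. A state $\rho$ is in Class R if there are $m\ge1$, local filters $\mathcal F_1,\dots,\mathcal F_K$ and a set $G$ such that
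$$\tau=(\mathcal F_1\otimes\cdots\otimes\mathcal F_K)(\rho^{\otimes m})\quad\text{satisfies}\quad\|\tau\|_G>\operatorname{Tr}\tau .$$

**Definition 3 (Test measurements).** On $\mathbb C^D$, the settings are $t=0$ and the vectors $t\in\{(\pm1\pm i)/\sqrt2\}^D$. The outcomes are $b\in[D]$. Put $\Pi_{b|0}=|b\rangle\langle b|$, and for $t\ne0$ put
$$\Pi_{b|t}=\frac{zz^\dagger}{D},\qquad z_j=t_j\,e^{2\pi i jb/D}.$$
Each setting is a measurement in an orthonormal basis.

**Theorem 2 (Bound for local correlations).** *Let $\tau\succeq0$ act on $\bigotimes_k\mathbb C^{D_k}$, with $\eta=\operatorname{Tr}\tau\in(0,1]$. Suppose a local correlation $P$, with outputs $b_k\in[D_k]\cup\{\perp\}$, satisfies*
$$P(b\mid t)=\operatorname{Tr}\big[\tau\,(\Pi_{b_1|t_1}\otimes\cdots\otimes\Pi_{b_K|t_K})\big]\quad\text{whenever no }b_k\text{ equals}\perp.\tag{3}$$
*Then, for every $G$,*
$$\frac{\|\tau\|_G}{\eta}\le e\,(2p)^K,\qquad p=\max\Big\{2,\ \ln\frac{D_1\cdots D_K}{\eta}\Big\}.\tag{4}$$

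Appendix B contains the proof. It reconstructs $\tau$ from the measurement statistics by a linear formula. Applied to a deterministic strategy, the same formula gives a product of operators. These operators need not be positive, but their Hilbert–Schmidt norms are small, and by (2) that is enough.

**Theorem 3 (Main theorem).** *Every state in Class R is many-copy nonlocal, and hence gives the gains in Theorem 1(b) and (c). More precisely, take $m,\tau,G$ as in Definition 2, let $D_k$ be the output dimension of $\mathcal F_k$, and put*
$$\eta=\operatorname{Tr}\tau,\qquad R=\|\tau\|_G/\eta>1,\qquad \ell=\max\{2,\ln(D_1\cdots D_K/\eta)\}.$$
*Then $\rho^{\otimes mr}$ is nonlocal whenever $R^r>e(2r\ell)^K$.*

*Proof.* Divide the copies into $r$ blocks of size $m$. Party $k$ completes $\mathcal F_k$ to a two-outcome instrument and applies it to each block. If any application fails, it outputs $\perp$. Otherwise it holds a system of dimension $D_k^r$, and it outputs the result of the test measurement $t_k$ in that dimension.

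For each $t_k$, this whole procedure is one local POVM. The resulting correlation satisfies (3) for $\tau^{\otimes r}$, which has trace $\eta^r$. If the correlation were local, (2) and (4) would give $R^r\le e(2r\ell)^K$. Since $R>1$, this fails for large $r$. ∎

**Remark 1 (Cost of classical simulation).** Reproducing this correlation exactly requires exponentially much classical communication. Suppose shared randomness and $c$ broadcast bits suffice. Let the parties guess the transcript at random, each outputting $\perp$ if the guess conflicts with its own input. This gives a local correlation satisfying (3) for $2^{-c}\tau^{\otimes r}$. By (4),
$$c\ge\tfrac12(R^r/e)^{1/K}-r\ell .$$

### 3.3 Distillable states

Call $\rho$ *distillable* if local operations and classical communication on some $\rho^{\otimes m}$ can give two of the parties a two-qubit state arbitrarily close to $|\Phi\rangle$.

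**Proposition 1.** *Every distillable state is in Class R.*

*Proof.* Choose a protocol whose output has overlap greater than $1/2$ with $|\Phi\rangle$. Its output is a sum, over transcripts, of operators $\tau$ produced by local filters. The remaining parties have output dimension 1. For at least one transcript, $\langle\Phi|\tau|\Phi\rangle>\frac12\operatorname{Tr}\tau$.

Let $G$ consist of one of the two parties, and use the basis $X_\mu=\sigma_\mu/\sqrt2$, with $\sigma_0=I$, on both sides. Then
$$2|\Phi\rangle\langle\Phi|=X_0\otimes X_0+X_1\otimes X_1-X_2\otimes X_2+X_3\otimes X_3 .$$
The trace norm of a matrix is at least the sum of the absolute values of its diagonal entries. Hence $\|\tau\|_G\ge2\langle\Phi|\tau|\Phi\rangle>\operatorname{Tr}\tau$. ∎

The distillation protocol serves only to identify the filters. None of its messages is ever sent.

**Remark 2 (An exact noise threshold).** Let each qubit of $|\Phi\rangle$ be completely depolarized with probability $\delta$. Then let each be lost, meaning replaced by an orthogonal flag, with any probability below 1. Filtering out the flags leaves a state whose overlap with $|\Phi\rangle$ is $(1+3(1-\delta)^2)/4$. Unbounded gains are therefore available when
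$$\delta<1-1/\sqrt3\approx42.3\%,$$
*whatever the loss*. For all other $\delta$ the state is separable.

### 3.4 Gaussian states and bound entanglement

Class R also contains states from which nothing can be distilled. The $3\times3$ bound entangled states of P. Horodecki and the Tiles state violate the realignment criterion [18], so Theorem 3 applies to them without filtering. Bound entanglement was earlier shown to help when *quantum* messages are sent [19]. Here every channel is classical.

For bipartite Gaussian states, which can also be bound entangled [20], the criterion detects all entanglement.

**Proposition 2.** *Every entangled bipartite bosonic Gaussian state with finitely many modes is in Class R.*

Appendix C constructs the filters.

**Corollary 1 (Complete characterization).** *Let $\rho$ be a $2\times2$ state, a $2\times3$ state, or a bipartite Gaussian state. The following are equivalent.*

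1. *$\rho$ is entangled.*
2. *$\rho$ is many-copy nonlocal.*
3. *$C^\rho>C^{\rm C}$ for some two-user MAC.*
4. *For all $q\ge2$ and $\epsilon>0$, some two-user MAC with $q$ outputs has $C^{\rm C}\le\epsilon$ and $C^\rho\ge\log q-\epsilon$.*

*Proof.* Entangled $2\times2$ and $2\times3$ states are distillable [21]. So $1\Rightarrow2$ follows from Propositions 1 and 2 and Theorem 3. Theorem 1 gives $2\Rightarrow4\Rightarrow3\Rightarrow2$. Copies of a separable state produce only local correlations, so $2\Rightarrow1$. ∎

Table 1 collects the conclusions.

**Table 1.** States that give unbounded capacity gains.

| Shared state | Unbounded gain |
|---|---|
| Two qubits, or a qubit and a qutrit | if and only if entangled |
| Bipartite Gaussian, any number of modes | if and only if entangled |
| Split photon (1) | if and only if $\kappa>0$ |
| EPR pair with depolarization $\delta$ and any loss below 1 | if and only if $\delta<1-1/\sqrt3$ |
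| Distillable, any dimension and number of parties | always |
| Violating realignment, including bound entangled | always |

### 3.5 Point-to-point channels

The characterization fails if the pairs are shared between a transmitter and a receiver. In that model [2], the receiver may measure its halves after seeing $Y^n$. Consider
$$\rho_\gamma=\gamma|\Phi\rangle\langle\Phi|+(1-\gamma)I/4,$$
which is entangled for $\gamma>1/3$.

**Theorem 4.** *Let $0\le\gamma\le(\sqrt{13}-1)/6\approx0.434$. No number of copies of $\rho_\gamma$, shared by the transmitter and the receiver, increases the capacity of any classical point-to-point channel with causal CSIT. The same holds with non-causal CSIT.*

See Appendix D for the proof.

## 4 Conclusion

Every distillable state and every entangled bipartite Gaussian state is Bell nonlocal given enough copies. Each can turn an almost useless classical MAC into an almost noiseless one.

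The result has three limits. First, the channels are built for the given state, and their alphabets and entanglement consumption are very large. Finding small or naturally occurring examples is a separate task. Second, we do not decide whether every entangled state is many-copy nonlocal. A bipartite counterexample would have to be bound entangled and to satisfy the realignment criterion after every filtering of every tensor power. Third, the exact threshold for the depolarized GHZ states of [1], with $K\ge3$, is not determined here.

## Appendix A: Proof of Theorem 1

### A.1 Amplifying a violation

The next lemma is a threshold form of parallel repetition for independent questions. The method is that of [22], and we include a proof for completeness.

**Lemma 1.** *Let $\rho$ be many-copy nonlocal. There are finite sets $\mathcal T_k$ and a constant $c>0$ such that, for all large $r$, some game with questions uniform on $\mathcal T_1^r\times\cdots\times\mathcal T_K^r$ has the following properties. Every local strategy wins with probability at most $2^{-cr}$. Some strategy using copies of $\rho$ loses with probability at most $2^{-cr}$.*

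*Proof.* Separate a nonlocal correlation from the local polytope by a linear functional, and rescale it. This gives a payoff $v(t,b)\in[0,1]$ with the following property. Under uniform questions, every local strategy has mean payoff at most $\omega$, while copies of $\rho$ achieve $\omega^*>\omega$. Fix $\omega<\beta<\theta<\omega^*$, and let $B$ be the number of answer tuples.

Play $r$ instances at once, with payoffs $v_1,\dots,v_r$. Declare a win if their average $\bar v$ is at least $\theta$. By Hoeffding's inequality, independent quantum play loses with probability at most $e^{-2r(\omega^*-\theta)^2}$.

Now fix a deterministic strategy. Let $I_1,I_2,\dots$ be independent and uniform on $[r]$, and put
$$M_l=\mathbb E[\bar v^{\,l}]=\mathbb E[v_{I_1}\cdots v_{I_l}].$$
Condition on $I_1,\dots,I_l$ and on the questions and answers $(t_E,b_E)$ in $E=\{I_1,\dots,I_l\}$. This restricts each player's questions separately, so the players remain independent.

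The conditional law of the questions outside $E$ has relative entropy $d=\ln(1/\Pr(b_E\mid t_E))$, in nats, from the uniform law. In a coordinate $i\notin E$, the players' conditional response rules form a local strategy. Its mean payoff is at most $\omega+\Delta_i$, where $\Delta_i$ is the total variation distance of that coordinate's questions from uniform. Pinsker's inequality and superadditivity of relative entropy give $\sum_{i\notin E}\Delta_i^2\le d/2$. Hence the conditional mean of $v_{I_{l+1}}$ is at most
$$\omega+l/r+\sqrt{d/(2r)}.$$

Suppose $M_l>0$, and weight the conditioning data by $v_{I_1}\cdots v_{I_l}/M_l$. Under this probability law, the mean of $e^d$ is at most $B^l/M_l$. Jensen's inequality gives
$$M_{l+1}\le M_l\Big(\omega+\frac lr+\sqrt{\frac{\ln(B^l/M_l)}{2r}}\Big).\tag{5}$$

Choose $\xi>0$ with $\omega+\xi+\sqrt{\xi\ln(B/\beta)/2}\le\beta$. We show by induction that $M_l\le\beta^l$ for $l\le\xi r$, starting from $M_0=1$. Let $l+1\le\xi r$. If $M_l\le\beta^{l+1}$, then $M_{l+1}\le M_l\le\beta^{l+1}$. Otherwise $\ln(B^l/M_l)\le\xi r\ln(B/\beta)$, and (5) gives $M_{l+1}\le\beta M_l\le\beta^{l+1}$.

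Markov's inequality now gives $\Pr(\bar v\ge\theta)\le(\beta/\theta)^{\lfloor\xi r\rfloor}$. ∎

### A.2 Part (a)

In an assisted scheme, the whole operation of Transmitter $k$ is a POVM with setting $(w_k,s_k^n)$ and outcome $x_k^n$. If the resulting correlation is local, its local model is a classical scheme with the same error probability. ∎

### A.3 Part (b)

Take the game of Lemma 1. Let $S_k$ be the question of player $k$. Let the input be $X_k=(B_k,U_k)$, where $B_k$ is an answer and $U_k\in\mathbb Z_q$. Define
$$Y=U_1+\cdots+U_K+Z\pmod q,$$
where $Z=0$ if the answers win, and $Z$ is a fresh uniform symbol otherwise.

In a classical scheme, fix the messages, $J$, and the states at all times other than $i$. The answers at time $i$ then form a local strategy, so they win with probability at most $2^{-cr}$. Therefore
$$I(W_1,\dots,W_K;Y^n\mid J)\le n\log q-H(Y^n\mid\text{all inputs and states})\le n2^{-cr}\log q .$$
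Fano's inequality gives $C^{\rm C}\le2^{-cr}\log q$.

With assistance, play the quantum strategy on fresh copies at each time, and let $\delta\le2^{-cr}$ be its losing probability. The noise $Z$ is then i.i.d. and independent of the $U_k$, with entropy at most $H_b(\delta)+\delta\log q$. Hence
$$C^\rho\ge(1-\delta)\log q-H_b(\delta).$$
Take $r$ large. ∎

### A.4 Part (c)

Let the input $X_k=(T_k,B_k)$ consist of a question and an answer. Let $Y=T=(T_1,\dots,T_K)$ on a win, and let $Y$ be an erasure otherwise. Put $L=r\sum_k\log|\mathcal T_k|$.

With assistance, use the $T_k$ as channel inputs and obtain the $B_k$ by measurement. Uniform inputs achieve the sum-rate $I(T;Y)\ge L(1-2^{-cr})$.

The classical sum-capacity is the maximum of $H(Y)$ over independent inputs [23]. Fix such inputs, and let $w$ be their winning probability. Then
$$H(Y)\le1+\min\{wL,\ H(T)\}.$$
Under uniform questions, the same response rules win with probability at most $2^{-cr}$. Data processing for relative entropy therefore gives $L-H(T)\ge wcr-1$. Treating $w\le1/2$ and $w>1/2$ separately,
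$$C^{\rm C}\le\max\{1+L/2,\ L+2-cr/2\}.$$
The gap grows linearly in $r$. ∎

## Appendix B: Proof of Theorem 2

First consider one party, in dimension $D$. Draw $t=0$ with probability $1/2$, and otherwise draw a uniform nonzero setting. With $z$ as in Definition 3, define
$$\Theta_{b|0}=2|b\rangle\langle b|,\qquad \Theta_{b|t}=2(zz^\dagger-I)\quad(t\ne0).$$

**Step 1: reconstruction.** We claim that every matrix $X$ satisfies
$$\mathbb E_t\sum_{b}\operatorname{Tr}[X\Pi_{b|t}]\,\Theta_{b|t}=X.\tag{6}$$
The setting $t=0$ contributes the diagonal of $X$.

For fixed $b$ and uniform $t\ne0$, the entries $z_j$ are independent, with $|z_j|=1$ and $\mathbb Ez_j=\mathbb Ez_j^2=0$. For $j\ne j'$, it follows that $\mathbb E[z_j\bar z_{j'}\bar z_lz_{l'}]$ equals 1 if $(l,l')=(j,j')$, and 0 otherwise. Thus $\mathbb E[(z^\dagger Xz)(zz^\dagger-I)]$ is the off-diagonal part of $X$. The sum over $b$ cancels the factor $1/D$ in $\Pi_{b|t}$, which proves (6).

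**Step 2: moments.** Let $H$ be Hermitian with $\|H\|_2=1$. For fixed $b$ and uniform $t\neq0$, the variable
$$Q=\operatorname{Tr}[H(zz^\dagger-I)]$$
is a real polynomial of degree at most two in $2D$ independent uniform signs. The calculation in Step 1 gives $\mathbb EQ^2=\sum_{j\ne j'}|H_{jj'}|^2\le1$.

Bonami's inequality [24, Thm. 9.21] states that such a polynomial satisfies $(\mathbb E|Q|^p)^{1/p}\le(p-1)(\mathbb EQ^2)^{1/2}$ for $p\ge2$. Also $|\operatorname{Tr}[H\Theta_{b|0}]|\le2$. Hence
$$\mathbb E_t\sum_b\big|\operatorname{Tr}[H\Theta_{b|t}]\big|^p\le D(2p)^p.\tag{7}$$

**Step 3: deterministic responses.** Let $f$ map settings to $[D]\cup\{\perp\}$. Put $\Theta_{\perp|t}=0$, and define
$$\alpha(f)=\Pr_t(f(t)\ne\perp),\qquad A(f)=\mathbb E_t\,\Theta_{f(t)|t}.$$
By Hölder's inequality and (7),
$$\operatorname{Tr}[HA(f)]\le\alpha(f)^{1-1/p}\Big(\mathbb E_t\sum_b|\operatorname{Tr}[H\Theta_{b|t}]|^p\Big)^{1/p}\le2p\,D^{1/p}\alpha(f)^{1-1/p}.$$
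Since $A(f)$ is Hermitian, maximizing over $H$ gives
$$\|A(f)\|_2\le2p\,D^{1/p}\alpha(f)^{1-1/p}.\tag{8}$$

**Step 4: local correlations.** Write $P$ as an average of deterministic strategies $(f_1,\dots,f_K)$, and draw the $K$ settings independently. Apply (6) to each tensor factor of $\tau$ and use (3). This gives
$$\tau=\mathbb E_f\big[A(f_1)\otimes\cdots\otimes A(f_K)\big].$$
Summing (3) over the outputs with no $\perp$, and averaging over the settings, gives $\mathbb E_f\prod_k\alpha(f_k)=\eta$. By the triangle inequality, (2), (8) and Jensen's inequality,
$$\|\tau\|_G\le\mathbb E_f\prod_k\|A(f_k)\|_2\le(2p)^K(D_1\cdots D_K)^{1/p}\,\eta^{1-1/p}.$$
The choice of $p$ makes $(D_1\cdots D_K/\eta)^{1/p}\le e$, which proves (4). ∎

## Appendix C: Proof of Proposition 2

We take a second-moment entanglement witness, as in [25], and convert it into filters whose outputs are moment matrices, as in [26].

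Call the parties $A$ and $B$. Mode $j$ has annihilation operator $a_j=(q_j+ip_j)/\sqrt2$. Local displacements make all means zero. Let $V$ be the covariance matrix of the quadratures, normalized so that the vacuum has covariance $I/2$.

**Step 1: a witness.** Let $\mathcal K$ be the set of real symmetric matrices $V'\succeq V'_A\oplus V'_B$, where $V_A'$ and $V_B'$ range over the covariance matrices of local states. This set is closed and convex. Werner and Wolf [20] proved that a Gaussian state is separable if and only if its covariance matrix lies in $\mathcal K$. So $V\notin\mathcal K$, and some real symmetric $Z$ satisfies
$$\operatorname{Tr}[ZV]<\inf_{V'\in\mathcal K}\operatorname{Tr}[ZV'].\tag{9}$$
Since $\mathcal K$ is closed under adding positive semidefinite matrices, $Z\succeq0$. Adding a small multiple of $I$ preserves (9), so we may assume $Z\succ0$.

Local symplectic changes of variables preserve $\mathcal K$ and are implemented by local unitaries. By Williamson's theorem, we may therefore assume that the blocks $Z_A$ and $Z_B$ are diagonal, with one value $\zeta_j>0$ for both quadratures of mode $j$. Put
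$$N_A=\sum_{j\in A}\zeta_ja_j^\dagger a_j,\qquad N_B=\sum_{j\in B}\zeta_ja_j^\dagger a_j,\qquad \Gamma=Z_A^{1/2}V_{AB}Z_B^{1/2}.$$
Positivity of $Z$ gives $Z_{AB}=Z_A^{1/2}OZ_B^{1/2}$ for some contraction $O$. Taking $V'=I/2$ in (9) yields
$$2\langle N_A\rangle+2\langle N_B\rangle+2\operatorname{Tr}[O^{\mathsf T}\Gamma]<0.$$
Hence
$$\|\Gamma\|_1>\langle N_A\rangle+\langle N_B\rangle.\tag{10}$$

**Step 2: the filters.** Let $P_L$ project onto the states of party $A$ with at most $L$ photons. Number its modes from 1. For $\varepsilon>0$, put $c_0=I$ and $c_j=\sqrt{\varepsilon\zeta_j}\,a_jP_L$. Define
$$\mathcal F_A(X)=\sum_{j,l\ge0}\operatorname{Tr}[c_jXc_l^\dagger]\,|j\rangle\langle l|,$$
and define $\mathcal F_B$ in the same way.

The map $\mathcal F_A$ is conjugation by the bounded operator $\sum_j|j\rangle\otimes c_j$, followed by a partial trace. A positive multiple of it is therefore a filter. Scaling does not affect Definition 2, so we work with $\tau=(\mathcal F_A\otimes\mathcal F_B)(\rho)$.

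The adjoint of $\mathcal F_A$ sends $I$ to $I+\varepsilon N_AP_L$. It acts on the following orthonormal Hermitian operators by
$$|0\rangle\langle0|\mapsto I,\qquad \frac{|0\rangle\langle j|+|j\rangle\langle0|}{\sqrt2}\mapsto\frac{c_j+c_j^\dagger}{\sqrt2},\qquad \frac{|0\rangle\langle j|-|j\rangle\langle0|}{i\sqrt2}\mapsto\frac{c_j-c_j^\dagger}{i\sqrt2}.$$
Without the cutoff, the last two images are $\sqrt{\varepsilon\zeta_j}\,q_j$ and $\sqrt{\varepsilon\zeta_j}\,p_j$.

A Gaussian state has finite photon-number moments of all orders, so the expectations involved converge as $L\to\infty$. The matrix in Definition 1 therefore has two disjoint diagonal blocks, one equal to $1$ and the other tending to $\varepsilon\Gamma$. Its trace norm is at least the sum of theirs. Thus
$$\liminf_{L\to\infty}\|\tau\|_{\{A\}}\ge1+\varepsilon\|\Gamma\|_1,$$
$$\lim_{L\to\infty}\operatorname{Tr}\tau=1+\varepsilon(\langle N_A\rangle+\langle N_B\rangle)+\varepsilon^2\langle N_A\otimes N_B\rangle .$$
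By (10), choosing $\varepsilon$ small and then $L$ large gives $\|\tau\|_{\{A\}}>\operatorname{Tr}\tau$. ∎

## Appendix D: Proof of Theorem 4

Let $\Lambda(X)=\gamma X+(1-\gamma)\operatorname{Tr}[X]\,I/2$. Let $\mathcal M$ measure a uniformly random Pauli observable $\sigma_j$ and record $(j,\pm)$. Both maps act as the identity on an additional finite-dimensional system $E$, and a star denotes the adjoint.

The next lemma is a comparison of the "completely less noisy" type [27]. We recall a similar non-positive lift from recent work of C. Zhu and X. Wang on zero-capacity channels, and claim no novelty for that device.

**Lemma 2.** *If $\gamma\ge0$ and $\gamma+3\gamma^2\le1$, then all states $\alpha,\beta$ of a qubit and $E$ satisfy*
$$D(\Lambda\alpha\|\Lambda\beta)\le D(\mathcal M\alpha\|\mathcal M\beta).$$

*Proof.* Write an operator as $x=I\otimes x_0+u$, where $u=\sum_{j=1}^3\sigma_j\otimes x_j$. On the output of $\mathcal M$, define $\hat x$ to have blocks $\hat x(j,\pm)=x_0\pm3\gamma x_j$. The map $x\mapsto\hat x$ is linear and preserves the identity and adjoints.

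Put
$$F=I\otimes x_0^\dagger x_0+\gamma\sum_{j}\sigma_j\otimes(x_0^\dagger x_j+x_j^\dagger x_0),\qquad \Sigma=I\otimes\sum_{j}x_j^\dagger x_j,$$
with sums over $j=1,2,3$. The measurement operators of $\mathcal M$ are $(I\pm\sigma_j)/6$, so expanding gives
$$\mathcal M^*(\hat x^\dagger\hat x)=F+3\gamma^2\Sigma,\qquad \Lambda^*(x^\dagger x)=F+\gamma u^\dagger u+(1-\gamma)\Sigma .$$
Consequently,
$$\mathcal M^*(\hat x^\dagger\hat x)\preceq\Lambda^*(x^\dagger x).\tag{11}$$

Kosaki's formula [28] states that, in nats,
$$D(\alpha\|\beta)=\sup_{N,\,x(\cdot)}\Big\{\ln N-\int_{1/N}^\infty\big(\operatorname{Tr}[\alpha\, y(s)^\dagger y(s)]+s^{-1}\operatorname{Tr}[\beta\, x(s)x(s)^\dagger]\big)\frac{ds}s\Big\}.$$
Here $N$ is a positive integer, $x(\cdot)$ is an operator-valued step function with finite range, and $y=I-x$.

Take any $x(\cdot)$ in the formula for $(\Lambda\alpha,\Lambda\beta)$, and use $\hat x(\cdot)$ in the formula for $(\mathcal M\alpha,\mathcal M\beta)$. Applying (11) to $y(s)$ and to $x(s)^\dagger$ shows that the integrand does not increase. ∎

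*Proof of Theorem 4.* Regard each copy of $\rho_\gamma$ as a perfect pair whose receiver half passes through $\Lambda$ just before decoding. Let the code have rate $R_0$ and length $n$. By Fano's inequality and the Holevo bound, $nR_0-o(n)$ is at most the mutual information between the message $W$ and everything the receiver holds.

This mutual information is an average of relative entropies. By Lemma 2, it does not decrease when the maps $\Lambda$ are replaced by $\mathcal M$, one at a time. Hence
$$nR_0-o(n)\le I(W;Y^n,J),$$
where $J$ lists the measurement records.

These measurements are fixed and commute with the transmitter's operations, so they may be performed before communication begins. Then $J$ is independent of $(W,S^n)$. Given $J$, the transmitter is a randomized classical encoder with the same kind of CSIT. The classical converses of Shannon and of Gelfand and Pinsker [23, Ch. 7] bound $I(W;Y^n\mid J)$ by $n$ times the corresponding unassisted capacity. ∎
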